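\documentclass{amsart}
\usepackage{amssymb,amsmath,fullpage}
\usepackage[all]{xy}

\newcommand{\zed}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\slmf}{\mathfrak{sl}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Length of the Lee-Gornik Spectral Sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57K18}
\keywords{Equivariant Khovanov-Rozansky homology, Lee-Gornik spectral sequence, torsion width, crossing number}

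\begin{abstract}
Wu showed that the length of a Lee-Gornik spectral sequence is the torsion width of the corresponding equivariant $\slmf(N)$ Khovanov-Rozansky homology over $\C[a]$. For every $N\geq2$ and every potential, we determine up to a constant factor the largest torsion width of a knot or link with at most $c$ crossings. It has order $\sqrt c$ if the derivative of the potential has $N$ distinct roots, is zero if the derivative has only one root, and has order $c$ in all other cases.

As a consequence, for every $n\geq 1$ there is a knot whose $n$-th Lee differential is non-zero. This answers a question of Manolescu and Marengon.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

In \cite{Wu}, Wu computed every page of the Lee-Gornik spectral sequence from the cyclic summands of equivariant $\slmf(N)$ Khovanov-Rozansky homology. His theorem leaves open how large these summands can be, and so how long the spectral sequence can run. We settle this for all the potentials he considered. Throughout, $N\geq2$ and links are oriented.

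\subsection{The torsion width}
Let $\deg x=2$ and $\deg a=2k$, where $k$ is a positive integer. Fix a potential
\begin{equation}\label{def-P}
P(x,a)=x^{N+1}+\sum_{j=1}^{\lfloor N/k\rfloor}\lambda_ja^jx^{N+1-jk},\qquad \lambda_j\in\C.
\end{equation}
Krasner's equivariant version \cite{Krasner} of the construction in \cite{KR} assigns to a link $L$ a bigraded $\C[a]$-module $H_P(L)$. As Lobb observed \cite{Lobb}, it is a sum of shifted copies of $\C[a]$ and of modules $\C[a]/(a^r)$. The \emph{torsion width} $\tw_P(L)$ is the largest $r$ that occurs, or $0$ if there is no torsion.

The Lee-Gornik spectral sequence \cite{Lee,Gornik} runs from the $\slmf(N)$ homology of $L$ to its deformation at $a=1$. We index it as $\{(\tilde E^{(r)},d^{(r)})\}_{r\geq1}$, using the exact couple of \cite{Wu}.

\begin{theorem}\cite{Wu}\label{thm-Wu}
The rank of $d^{(r)}$ is the number of summands $\C[a]/(a^r)$ of $H_P(L)$. So the last non-zero differential, if there is one, is $d^{(w)}$ with $w=\tw_P(L)$. Moreover, $k\cdot\tw_P(L)$ is at most the thickness of the $\slmf(N)$ homology of $L$.
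\end{theorem}

Most later work concerns Lee's case $N=k=2$. There Alishahi and Dowlin \cite{AD} showed that the torsion width of a knot is $\lceil \mathfrak u_X/2\rceil$, where the $X$-torsion order $\mathfrak u_X$ is at most the unknotting number. Manolescu and Marengon \cite{MM} disproved the Knight Move Conjecture with a knot of torsion width $2$. They asked whether, for each $n\geq3$, some knot has a non-zero $n$-th Lee differential. Sch\"utz \cite{Schuetz} found a knot with $\mathfrak u_X=4$, whose torsion width is again $2$. We know of no earlier knot with a non-zero third Lee differential over $\mathbb Q$, and of no earlier proof that $\tw_P$ is unbounded for some $P$.

\subsection{The growth of the torsion width}
Our main result is the following trichotomy.

\begin{theorem}\label{thm-main}
Let $P$ be of form \eqref{def-P}, and let $m$ be the largest multiplicity of a root of $\partial_xP(x,1)$. Let $c$ be a positive integer and $L$ any link with at most $c$ crossings.
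\begin{enumerate}
\item If $m=1$, then $k\cdot\tw_P(L)\leq 990(N-1)\sqrt c$, and there is a knot $K$ with at most $c$ crossings such that
\[
k\cdot\tw_P(K)\geq (N-1)\Big(\frac{\sqrt c}{84}-2\Big).
\]
\item If $1<m<N$, then $k\cdot\tw_P(L)\leq N^2c$, and there is a knot $K$ with at most $c$ crossings such that
\[
k\cdot\tw_P(K)\geq \frac{N-m}{3m(m-1)}\,c-3N.
\]
\item If $m=N$, then $\tw_P(L)=0$.
\end{enumerate}
\end{theorem}

Part (3) and the upper bound in Part (2) are elementary. The content lies in the two lower bounds and in the square root upper bound. The bounds in Part (1) agree asymptotically up to an absolute constant, so the dependence on $N$ is sharp there too. We do not determine the best constants.

\begin{corollary}\label{cor-Lee}
Let $P=x^{N+1}-(N+1)ax$, the potential of Lee and Gornik. For every $n\geq1$ there is a knot whose last non-zero differential is $d^{(n)}$. In particular, for every $n\geq1$ the Lee differential of bidegree $(1,4n)$ is non-zero for some knot.
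\end{corollary}

\subsection{The ideas of the proofs}
Both lower bounds come from the top homological degree, where homology is a cokernel.

For a simple root, we place full twists on three strands along a square lattice on the sphere. The resulting knot bounds two surfaces in the $4$-ball, which correspond to the two checkerboard smoothings of the lattice. Their classes become proportional at $a=1$. But any chain of relations between them passes through smoothings with far fewer circles, and these exist only in high polynomial degree. The circle count is a contour estimate in the manner of Peierls \cite{Peierls}. Full twists on oppositely oriented strands also occur in the examples of \cite{MM,Schuetz}, and Rozansky \cite{Rozansky} studied the extreme terms of their Khovanov complexes. In Floer homology, Juh\'asz and Zemke \cite{JZ} compared two surfaces through the order of the difference of their classes.

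For a multiple root, we use a cyclic chain of square webs instead. The upper bound in Part (1) follows from a cutting inequality and the planar separator theorem of Lipton and Tarjan \cite{LT}.

\subsection{Organization of this paper}
Section \ref{sec-background} lists the known facts that we use and proves the elementary parts of Theorem \ref{thm-main}. Section \ref{sec-simple} proves the lower bound in Part (1) and Corollary \ref{cor-Lee}. Section \ref{sec-multiple} proves the lower bound in Part (2), and Section \ref{sec-upper} the upper bound in Part (1).

\section{Webs, Foams and $H_P$}\label{sec-background}

\subsection{Torsion orders}
We adjoin a variable $t$ of degree $2$ with $t^k=a$, and put
\[
p(x)=\frac{1}{N+1}\,\partial_xP(x,t^k),\qquad \theta(x,y)=\frac{p(x)-p(y)}{x-y}.
\]
Then $p=\prod(x-\xi t)$, where $\xi$ runs over the roots of $\partial_xP(x,1)$ with multiplicity. We call these simply the \emph{roots}.

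For a finitely generated graded $\C[t]$-module $M$, let $\ord M$ be the least $r\geq0$ such that $t^r$ kills the torsion of $M$. For a complex, $\ord$ refers to its homology. The module $H(L)=H_P(L)\otimes_{\C[a]}\C[t]$ satisfies
\[
\ord H(L)=k\cdot\tw_P(L).
\]
A hat denotes specialization at $t=1$, and $\{s\}$ raises degrees by $s$. The following are immediate from the structure theorem over $\C[t]$ and the K\"unneth formula.
\begin{itemize}
\item[(T1)] A homogeneous element of $M$ is torsion if and only if it vanishes in $\hat M$.
\item[(T2)] If $t^r\id_M$ factors through $M'$, then $\ord M\leq \ord M'+r$.
\item[(T3)] For finite graded free complexes, $\ord(C\otimes C')\leq\max\{\ord C,\ord C'\}$.
\end{itemize}

\subsection{Webs and foams}
We use the foam description of Krasner's homology given by Robert and Wagner \cite{RoW}, in the local form of \cite{ETW}. See \cite{QR,RW} for the comparison of foams with matrix factorizations. The equivariant parameters are specialized to the coefficients of $p$.

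Webs in a disk with fixed boundary form a graded $\C[t]$-linear category, compatible with planar gluing. We close it under shifts, direct sums and direct summands. Closed webs are drawn on $S^2$, and $\cH(\Gamma)$ is the state space of a closed web $\Gamma$. We write $\bar W$ for the reflection of $W$ with its orientation reversed. A \emph{coloring} by an $N$-element set assigns a $j$-element subset to each edge labeled $j$, so that at each vertex the largest subset is the disjoint union of the other two. We need the following standard facts \cite{RoW,ETW}.

\begin{itemize}
\item[(F1)] $\cH(\Gamma)$ is graded free and multiplicative under disjoint union. Its graded rank is a sum of one monomial $q^d$ for each coloring. Here $d$ is a signed count, over all pairs of colors, of the circles formed by the edges that contain exactly one color of the pair.

\item[(F2)] If $W,W'$ have the same $b$ boundary points, all labeled $1$, then
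\[
\Hom(W,W')\cong\cH(\bar W\cup W')\{(N-1)b/2\}.
\]
Closing up foams gives a symmetric trace $\End(W)\to\C[t]$ of degree $-(N-1)b$. The induced pairing of $\Hom(W,W')$ with $\Hom(W',W)$ is perfect.

\item[(F3)] An edge labeled $j$ carries $j$ variables, whose symmetric polynomials act as \emph{decorations}. At a vertex, the alphabet of the thickest edge is the union of the other two. Decorations at boundary points commute with all morphisms. The decorations of the edge act through the coordinate ring $A_j$ of factorizations $p=ff'$ with $f$ monic of degree $j$, the variables being the roots of $f$. A circle labeled $j$ has state space $A_j\{-j(N-j)\}$. For label $1$, a saddle has degree $N-1$, and a tube between sheets with variables $x,y$ equals $\pm\theta(x,y)$.

\item[(F4)] Opening a digon with labels $i,j$ in an edge labeled $i+j$ extends scalars from symmetric polynomials to $(S_i\times S_j)$-invariant polynomials, with shift $\{-ij\}$. Fusing a small loop labeled $1$ along an edge labeled $j$ extends scalars by a root of $f'$, with shift $\{j+1-N\}$.

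\item[(F5)] Suppose all roots are simple and $t=1$. The decorations then split each web into summands indexed by its colorings by the roots. For a closed web, each of these summands is one-dimensional. See also \cite{Gornik,Wu-generic}.
\end{itemize}

On two oppositely oriented strands labeled $1$, let $I$ be the identity web and $e$ the web consisting of a cap and a cup. For $2\leq m\leq N$, let $O_m$ be the square below. It is obtained by fusing a circle labeled $m-1$ to both arcs of $e$. With quantum binomial coefficients denoting sums of shifted copies,
\begin{equation}\label{eq-square}
O_m=\vcenter{\xymatrix@R=13pt{
 & \ar[d]^{1}\\
\bullet\ar[u]^{1}\ar[d]_{m-1} & \bullet\ar[l]_{m}\\
\bullet\ar[r]_{m} & \bullet\ar[u]_{m-1}\ar[d]^{1}\\
\ar[u]^{1} & }}
\ \cong\ \qb{N-2}{m-2}I\ \oplus\ \qb{N-2}{m-1}e.
\end{equation}
This is the square switch relation of \cite{QR,RoW} for a ladder with ends labeled $(1,N-1)$ and two rungs labeled $m-1$. To see it, take the two arcs of $e$ as uprights. Then reverse one upright, changing its labels $j$ to $N-j$, by composing with the invertible vertices that have a leg labeled $N$.

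\subsection{The chain complex of a diagram}
A \emph{diagram} is a web in which edges labeled $1$ may cross. Its complex $C(D)$ is the planar tensor product of the complexes of its crossings, and we write $\ord D$ for $\ord C(D)$ when $D$ is closed. We follow the sign convention of \cite{KR,Wu}, which is the mirror of that in some of our other references. Let $\Gamma_0$ be the oriented resolution of a crossing and $\Gamma_1$ the wide edge. With homological degree $0$ underlined, positive and negative crossings give respectively
\begin{equation}\label{eq-crossings}
\Gamma_1\{N\}\xrightarrow{\chi_1}\underline{\Gamma_0}\{N-1\}
\qquad\text{and}\qquad
\underline{\Gamma_0}\{1-N\}\xrightarrow{\chi_0}\Gamma_1\{-N\}.
\end{equation}
If $x_1,x_2$ are the variables of the incoming edges, then $\chi_1\chi_0=\pm(x_1-x_2)$. Isotopic tangles have homotopy equivalent complexes. The variables at two points of one component of a tangle act by homotopic chain maps.

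\begin{lemma}\label{lemma-easy}
If $L$ has a diagram with $c$ crossings, then $\ord H(L)\leq N^2c$. If $p=(x-\xi t)^N$, then $\ord H(L)=0$.
\end{lemma}

\begin{proof}
By (T3), we may discard components without crossings. In a resolution, each pair of colors then gives at most $2c$ circles in (F1). The shifts in \eqref{eq-crossings} add up to at most $Nc$ in absolute value. So the complex has a homogeneous basis with degrees in $[-N^2c,N^2c]$. A summand $\C[t]/(t^r)$ of its homology requires two basis elements whose degrees differ by $2r$, and hence $r\leq N^2c$.

If $p=(x-\xi t)^N$, translating all variables by $\xi t$ identifies the complex with that of $p=x^N$, as in \cite{Wu}. That complex is extended from $\C$, so its homology is free.
\end{proof}

\section{Potentials with a Simple Root}\label{sec-simple}

In this section, $\xi$ is a simple root and $\tilde p=p/(x-\xi t)$. At $t=1$, a non-zero multiple $\pi$ of $\tilde p$ is an idempotent of $\hat A_1$. For a complex $Y$ of webs in a disk, let $\pi Y$ be the summand of $\hat Y$ obtained by applying $\pi$ at every boundary point. This use of idempotents goes back to \cite{BNM}. We call a chain map $Y\to Y'$ a \emph{$\pi$-equivalence} if it induces a homotopy equivalence $\pi Y\to\pi Y'$.

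\subsection{The full twist on three strands}
Take three strands, with the middle one oriented oppositely to the other two. Let $e_1,e_2$ be the two cap-cup diagrams and put $\mathcal T=\{e_1,e_2,e_1e_2,e_2e_1\}$. Let $\Delta$ be the half twist in which the two outer strands cross negatively. Its other two crossings are positive. Put $\Theta=\Delta^2$.

\begin{lemma}\label{lemma-twist}
$C(\Theta)$ is homotopy equivalent to a complex $G$ with the following properties.
\begin{enumerate}
\item $G^j=0$ for $j>0$, and $G^0$ is a direct sum of objects $X\{s\}$ with $X\in\mathcal T$ and $s\geq N-1$.
\item For $i=1,2$, there is a degree preserving $\pi$-equivalence $\sigma_i:e_i\{N-1\}\to G$ whose components in summands $X\{s\}$ with $X\neq e_i$ vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $\Delta$ so that the second and third strands cross first, and the first strand then passes across both. The first crossing is positive. So $C(\Delta)$ is the cone of a map $C(\Delta_1)\to C(\Delta_0)$, up to polynomial shifts, where $\Delta_j$ has $\Gamma_j$ in place of this crossing.

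A Reidemeister II move turns $\Delta_0$ into an element of $\mathcal T$, which lies in homological degree $0$. The diagram $\Delta_1$ has one crossing of each sign, so it contributes to degrees $-2,-1,0$ of the cone. Its last term has a wide edge at the negative crossing and the oriented resolution at the positive one. This web is the disjoint union of a square $O_2$ and a cup. By \eqref{eq-square}, it is a sum of shifts of elements of $\mathcal T$. A product of two elements of $\mathcal T$ is an element of $\mathcal T$, possibly with an extra circle. Therefore $C(\Theta)$ is equivalent to a complex $G$ in non-positive degrees such that $G^0$ is a sum of objects $X\{s\}$ with $X\in\mathcal T$.

A cup can be pulled through a full twist, so $\Theta e_i$ is isotopic to $e_i$. For $X\in\mathcal T$, it follows that $\bar X\cup\Theta$ is an unlink with at most two components. By (F2), the homotopy classes of chain maps $X\to G$ form the module
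\[
H^0(\bar X\cup\Theta)\{3(N-1)\},
\]
which vanishes in degrees below $N-1$. Suppose $G^0$ has a summand $X\{s\}$ with $s<N-1$. Its inclusion is a chain map $X\to G$ of degree $s$, and so equals $dh$ for some $h:X\{s\}\to G^{-1}$. Then $h$ splits off a summand of $G^{-1}$ that $d$ maps isomorphically onto $X\{s\}$, and we cancel the pair. Repeating this proves (1).

Define $\sigma_i$ as the equivalence $e_i\simeq C(\Theta e_i)$, followed by the saddle $C(\Theta e_i)\to C(\Theta)\simeq G$. A saddle composed with its reverse, in either order, is a tube. After applying $\pi$ at all its boundary points, the tube is the non-zero scalar $\pm\hat p'(\xi)$. So the saddle becomes an isomorphism once $\pi$ is applied both at the boundary and at the three points where $e_i$ meets $\Theta$. These three extra idempotents are homotopic to the identity on $\pi C(\Theta e_i)$ and on $\pi C(\Theta)$, because every component reaches the boundary. Hence $\sigma_i$ is a $\pi$-equivalence.

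Finally, a component of $\sigma_i$ is a map $e_i\to X$ of degree $N-1-s\leq0$. If $X\neq e_i$, then $\bar e_i\cup X$ has at most two circles, and $\Hom(e_i,X)$ lies in positive degrees by (F2). This proves (2).
\end{proof}

We also need the clasp $\Omega$, the full twist on two oppositely oriented strands with both crossings positive. By \eqref{eq-crossings}, $C(\Omega)$ lies in non-positive degrees. Its last term is $e$ together with a circle, shifted by $2(N-1)$. This is a sum of objects $e\{s\}$ with $s\geq N-1$. Since $\Omega e$ is isotopic to $e$, the construction of $\sigma_i$ also gives a degree preserving $\pi$-equivalence $\sigma:e\{N-1\}\to C(\Omega)$.

\subsection{A lattice on the sphere}
Fix an odd integer $n\geq3$. Let $\Lambda$ be the group of isometries of $\mathbb R^2$ generated by $z\mapsto-z$ and the translations by $2n\zed^2$. The quotient $\mathbb R^2/\Lambda$ is a sphere. The square grid with vertices $(\zed+\frac12)^2$ descends to a $4$-valent graph $Q$ on it, with $2n^2$ vertices and $4n^2$ edges. Four faces of $Q$ are digons, and the others are squares. We represent the vertices by those in $(0,2n)\times(0,n)$, which form $n$ rows and $2n$ columns.

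Color the face centered at $(i,j)$ black if $i+j$ is even, and white otherwise. As $n$ is odd, there are two digons of each color, and $n^2+1$ faces of each color. Orient every edge so that black is on its left.

Each vertex has two smoothings, both compatible with the orientation. Call the smoothed vertex \emph{black} if its two arcs follow the corners of the black faces, and \emph{white} otherwise. A \emph{state} is a smoothing of all vertices. The all-black and all-white states each have $n^2+1$ circles.

\begin{lemma}\label{lemma-barrier}
A state with $n^2-1$ or $n^2$ black vertices has at most $n^2+2-n/12$ circles.
\end{lemma}

\begin{proof}
Call an edge \emph{mixed} if its ends have different colors. There are at least $n$ mixed edges. This is clear if every row contains both colors. Otherwise some row has only one color. There are at least $n^2-1$ vertices of the other color. They meet at least $n$ columns, and each such column contains a mixed edge.

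Along a circle of the state, horizontal and vertical edges alternate, so its length $\ell$ is even. We claim that it bounds a face if $\ell\leq4$. Lift it to a path from a vertex $v$ to $gv$, where $g\in\Lambda$. If $\ell=2$, then $gv-v=(\pm1,\pm1)$. So $g$ is the half turn about the center of a square, and the circle bounds a digon. If $\ell=4$, the coordinates of $gv-v$ lie in $\{0,\pm2\}$. A half turn in $\Lambda$ moves $v$ by a vector with odd coordinates, and a non-trivial translation moves it by at least $2n$. So the lift closes up to a unit square, which proves the claim.

A circle bounding a face has no mixed edge. Thus the circles with $\ell\geq6$ have total length at least $n$, and each satisfies $\ell-4\geq\ell/3$. At most four circles have length $2$. If there are $\nu$ circles, summing over them gives
\[
4n^2-4\nu=\sum(\ell-4)\geq n/3-8.\qedhere
\]
\end{proof}

\subsection{The knots $K_n$}
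Divide each row into $n$ pairs of adjacent vertices. A \emph{domino} is a small disk around such a pair and the edge between them. Its boundary meets $Q$ in three points on the left and three on the right, with alternating orientations. The four smoothings of a domino are the four elements of $\mathcal T$. The two in which both vertices have the same color are $e_1$ and $e_2$.

Replace the contents of each of the $n^2$ dominoes by $\Theta$, running from left to right. This gives a link, each component of which contains one of the $3n^2$ remaining edges. Two edges that are consecutive around a domino form a copy of $e$ in a small disk near it. Replacing this $e$ by $\Omega$ is an oriented band sum. Since $Q$ is connected, we can make $l<3n^2$ such replacements, in disjoint disks, and obtain a knot $K_n$. It has at most $6n^2+2l\leq12n^2$ crossings.

\begin{theorem}\label{thm-simple}
If there is a simple root, then $\ord H(K_n)\geq(N-1)(n-36)/24$.
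\end{theorem}

\begin{proof}
Let $C$ be the planar tensor product of a copy of $G$ for each domino and a copy of $C(\Omega)$ for each clasp. It computes $H(K_n)$ and vanishes in positive homological degrees.

Choosing one of the given summands of the last term in each disk gives a summand of $C^0$. It is the state space of a state of $Q$, shifted by at least $(N-1)(n^2+l)$. Group these summands as
\[
C^0=C_+\oplus C_{\mathrm{mid}}\oplus C_-,
\]
according to whether the number of black vertices is greater than $n^2$, lies in $\{n^2-1,n^2\}$, or is less than $n^2-1$. By Lemma \ref{lemma-barrier}, $C_{\mathrm{mid}}$ vanishes in degrees below
\[
\beta=(N-1)(l-2+n/12).
\]

Similarly, $C^{-1}$ is a direct sum of pieces, each given by the term of degree $-1$ in one disk and a summand of the last term in every other disk. The differential maps a piece to states that agree outside that one disk. Their numbers of black vertices differ by at most $2$. So no piece has components in both $C_+$ and $C_-$. It follows that
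\begin{equation}\label{eq-split}
\text{the $C_+$-component of a homogeneous boundary of degree less than $\beta$ is a boundary.}
\end{equation}

Take the element $1\otimes\cdots\otimes1$ of the state space of the all-black state. Apply the appropriate $\sigma_i$ in every domino and $\sigma$ in every clasp, and call the resulting cycle $g_+$. Define $g_-$ in the same way from the all-white state. By Lemma \ref{lemma-twist}, $g_\pm\in C_\pm$, and
\[
\deg g_\pm=(N-1)(n^2+l)-(N-1)(n^2+1)=(N-1)(l-1).
\]

Set $t=1$ and apply $\pi$ at the boundary points of all the disks. Each of the two chain maps just used becomes a homotopy equivalence. Its source is spanned by $\pi\otimes\cdots\otimes\pi$. Since $K_n$ is a knot, the homology of its target is $\pi(x)H(\hat C)$, where $x$ is the variable at any one point outside the disks. So this space is one-dimensional, and each of $\pi(x)g_+$ and $\pi(x)g_-$ spans it.

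By (T1), the class of $\tilde p(x)g_+$ is not torsion, and there is an $\alpha\in\C$ for which the class of
\[
z=\tilde p(x)(g_+-\alpha g_-)
\]
is torsion. Choose $r=\ord H(K_n)$, so that $t^rz$ is a boundary. Its $C_+$-component $t^r\tilde p(x)g_+$ is not a boundary. By \eqref{eq-split},
\[
2r\geq\beta-\deg z=\beta-(N-1)(l+1)=(N-1)(n/12-3).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Part (1) of Theorem \ref{thm-main}]
We may assume the bound is positive. Let $n$ be the largest odd integer with $12n^2\leq c$. Then $n>\sqrt{c/12}-2$, and hence $(n-36)/24>\sqrt c/84-2$. Take $K=K_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Lee}]
We follow the crossing change argument of \cite{AD}. Let $K$ and $K'$ be knots that differ at one crossing. The polynomial $\theta(x_1,x_2)$ vanishes on $\Gamma_1$ by (F3). So multiplication by it on $\Gamma_0$ is a chain map from the positive complex in \eqref{eq-crossings} to the negative one. The identity of $\Gamma_0$ is a chain map in the other direction. Both composites are multiplication by $\theta(x_1,x_2)$.

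Here $k=N$ and $p=x^N-t^N$. On the homology of a knot, $\theta(x_1,x_2)$ acts as $Nx^{N-1}$, and $x\cdot x^{N-1}=t^N$. So (T2) gives $|\tw_P(K)-\tw_P(K')|\leq1$. By Theorem \ref{thm-simple}, $\tw_P$ is unbounded on knots. Unknotting by crossing changes, we see that it takes every non-negative integer value. Now apply Theorem \ref{thm-Wu}. For $N=2$, $d^{(n)}$ is the differential $d_n$ of \cite{MM}, up to mirror image, grading conventions and extension of scalars from $\mathbb Q$ to $\C$.
\end{proof}

\section{Potentials with a Multiple Root}\label{sec-multiple}

In this section, $\xi$ is a root of multiplicity $m$ with $2\leq m<N$, and $\tilde p=p/(x-\xi t)^m$. Write $O=O_m$. For $n\geq2$, let $\Gamma$ be the annular closure of a vertical stack of $n$ copies of $O$. The corresponding closures of $I^n$ and $e^n$ have $2$ and $n$ circles.

Let $R$ be the $\C[t]$-algebra generated by the symmetric polynomials of all edges of $\Gamma$, subject to the vertex relations in (F3). Let $J$ be the kernel of the surjection $R\to\C[x,t]$ that sends every variable to $x$. Put
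\[
M=\cH(\Gamma)/J\cH(\Gamma).
\]
We first realize $M$ in the homology of a knot, and then find torsion in it.

\subsection{The knots $K'_n$}
Let $S=\C[x_1,\dots,x_m]$ and $B=S\otimes_{S^{S_m}}S$. Write $x_i$ and $x'_i$ for the variables of the two factors. We omit polynomial shifts in this subsection.

There is a monoidal functor from Soergel bimodules over $S$ to webs on $m$ parallel strands; see \cite{QR,Wedrich,HRW}. It sends polynomials to decorations, and Rouquier complexes to the complexes of braids. It sends $B$ to the web that merges all the strands into an edge labeled $m$ and splits them again.

For a negative braid $\gamma$, let $F(\gamma)$ be its Rouquier complex, normalized to end in homological degree $0$. Let $\delta$ be the negative half twist. We recall four facts; see \cite{Rouquier} and \cite[Section 6]{EW}.
\begin{itemize}
\item $H^0(F(\gamma))$ is the bimodule $B/(x_i-x'_{w(i)})_{1\leq i\leq m}$, where $w$ is the permutation of $\gamma$.
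\item $B\otimes_SF(\gamma)\simeq B$, in homological degree $0$.
\item For a Soergel bimodule $X$, the bimodule $X\otimes_SB$ is a sum of copies of $B$.
\item $F(\delta)$ is equivalent to a complex $\cdots\to X\to\underline B\to0$ of Soergel bimodules.
\end{itemize}
The next lemma is the first step of the stabilization studied by Abel and Hogancamp \cite{AH}.

\begin{lemma}\label{lemma-Rouquier}
For a negative braid $\gamma$ with permutation $w$, the complex $F(\delta^2\gamma)$ is equivalent to one of the form $\cdots\to B^{\oplus j}\to\underline B\to0$. The entries of its last differential generate the ideal $(x_i-x'_{w(i)})_{1\leq i\leq m}$ of $B$.
\end{lemma}

\begin{proof}
Suppose $F(\gamma)\simeq(\cdots\to\underline Y\to0)$. Tensor on the left with the above model of $F(\delta)$, and replace the subcomplex $B\otimes_SF(\gamma)$ by $B$. This gives
\[
F(\delta\gamma)\simeq(\cdots\to X\otimes_SY\to\underline B\to0).
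\]
Apply this once more, with $\delta\gamma$ and $B$ in place of $\gamma$ and $Y$, to get the stated form. Every bimodule endomorphism of $B$ is multiplication by an element of $B$. The ideal generated by the entries is the annihilator of $H^0$, and $\delta^2\gamma$ has permutation $w$.
\end{proof}

\begin{lemma}\label{lemma-realize}
There is a knot $K'_n$ with at most $3m(m-1)n$ crossings such that one homological degree of $H(K'_n)$ is isomorphic to $M$.
\end{lemma}

\begin{proof}
In each copy of $O$, replace both vertical sides by $m-1$ parallel strands. Replace both edges labeled $m$, together with their ends, by braids $\delta^2\gamma$, where each $\gamma$ is a negative permutation braid. Since $\Gamma$ is connected, a resulting link with several components has two different components in one of these $2n$ braids. Changing the permutation there by a transposition merges them. So we can choose the permutations to get a knot $K'_n$. Each braid has at most $3\binom m2$ crossings.

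Use Lemma \ref{lemma-Rouquier} for each braid. The last term of the resulting complex is $\cH(\Gamma')$, where $\Gamma'$ is obtained from $\Gamma$ by splitting the middle of each vertical side into $m-1$ strands. The last homology is its quotient by the differences of the variables at the two ends of each strand of each braid. As $K'_n$ is a knot, this identifies all the variables. By (F4), $\cH(\Gamma')$ is obtained from $\cH(\Gamma)$ by extending scalars from symmetric polynomials to all polynomials on each vertical side. So the quotient is $\cH(\Gamma)\otimes_R\C[x,t]=M$.
\end{proof}

\subsection{The square at $t=1$}
At $t=1$, the decorations split any web $W$ into generalized eigenspaces. Let $W_\xi$ be the summand for the character that sends all variables to $\xi$. Put
\[
E=\End(I_\xi)=\C[x_1,x_2]/\big((x_1-\xi)^m,(x_2-\xi)^m\big),
\]
and let $\nn$ be the maximal ideal of $E$. The isomorphism in the next lemma is in line with the decomposition theorem of Rose and Wedrich \cite{RW}.

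\begin{lemma}\label{lemma-local}
There is an isomorphism $O_\xi\cong I_\xi$. There is also a morphism $\phi:e\to O$ of degree $-(m-1)(N-m-1)$ such that the induced map $e_\xi\to O_\xi\cong I_\xi$ is the saddle multiplied by a unit of $E$.
\end{lemma}

\begin{proof}
The objects $I_\xi$ and $e_\xi$ have local endomorphism rings. By \eqref{eq-square} and the Krull-Schmidt theorem, $O_\xi\cong I_\xi^{\oplus i}\oplus e_\xi^{\oplus j}$ for some $i,j$. Hence
\[
\Hom(I_\xi,O_\xi)\cong E^{\oplus i}\oplus\big(E/(x_1-x_2)\big)^{\oplus j}.
\]
On the other hand, $\bar I\cup O$ is a circle labeled $m$ with two digons. The factor $(x-\xi)^m$ of $\hat p$ is coprime to its cofactor, so the corresponding local ring of $\hat A_m$ is $\C$. By (F2) and (F4), $\Hom(I_\xi,O_\xi)\cong E$. This module is indecomposable, and $x_1\neq x_2$ in $E$. So $i=1$ and $j=0$.

The web $\bar e\cup O$ is a circle labeled $m-1$ with two loops fused to it. By (F2)--(F4), $\Hom(e,O)$ is generated over the decorations of $O$ by one element $\phi$, of degree
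\[
2(N-1)-(m-1)(N-m+1)-2(N-m)=-(m-1)(N-m-1).
\]
The decorations act on $O_\xi\cong I_\xi$ through $E$. So the image of $\phi$ generates the $E$-module $\Hom(e_\xi,I_\xi)$. The saddle also generates it, and $E$ is local.
\end{proof}

Use this isomorphism in each of the $n$ squares. Setting $t=1$ and projecting to the summand $\Gamma_\xi$ then gives a surjection
\[
\psi:\cH(\Gamma)\to E.
\]
It is $R$-linear for an action of $R$ on $E$ in which the left and right edges between consecutive squares act as $x_1$ and $x_2$. So $R$ acts through a surjective ring homomorphism $R\to E$. We have
\begin{equation}\label{eq-JE}
JE=\nn.
\end{equation}
Indeed, $J$ vanishes when all variables equal $\xi$, so $JE\subset\nn$. The sum of the variables of an edge labeled $m$ acts on $E$ as $m\xi$, because the local ring of $\hat A_m$ is $\C$. The difference between $mx_i$ and this sum lies in $J$, so $x_i-\xi\in JE$.

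\subsection{Torsion in $M$}

\begin{theorem}\label{thm-multiple}
$\ord H(K'_n)\geq\ord M\geq(n-1)(N-m)-(N-1)$.
\end{theorem}

\begin{proof}
Apply \eqref{eq-square} to every square. This gives $\cH(\Gamma)=\cH'\oplus\cH''$, where $\cH'$ collects the summands in which every square is replaced by a copy of $I$. The module $\cH'$ vanishes in degrees below
\[
\beta=-2(N-1)-n(m-2)(N-m).
\]
Each summand of $\cH''$ has $e$ in place of some square. It is killed by the difference of the variables of the two edges just below that square. So $\psi(\cH'')$ is killed by $x_1-x_2$. As a ring in $x_1-\xi$ and $x_2-\xi$, $E$ is graded and has no relations of order less than $m$. Hence $\psi(\cH'')\subset\nn^{m-1}$. The ideal $J$ is homogeneous and non-negatively graded, so \eqref{eq-JE} gives
\begin{equation}\label{eq-low}
\psi(v)\in\nn^m\quad\text{for every homogeneous } v\in J\cH(\Gamma)\text{ of degree less than }\beta.
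\end{equation}

Take $1\otimes\cdots\otimes1$ in the state space of the closure of $e^n$, and apply $\phi$ in all $n$ places. The result $y\in\cH(\Gamma)$ has degree $-n(N-1)-n(m-1)(N-m-1)$, so that
\[
\beta-\deg y=2n(N-m)-2(N-1).
\]
The $n$ disks and $n$ saddles form an annulus. By Lemma \ref{lemma-local} and (F3), $\psi(y)$ is a unit times $\hat\theta(x_1,x_2)$. The lowest order term of this element is a non-zero multiple of $\sum_{i=0}^{m-1}(x_1-\xi)^i(x_2-\xi)^{m-1-i}$. Put $z=\tilde p(x_1)y$, where $x_1$ is the variable of any one left edge between squares. As $\tilde p(x_1)$ becomes a unit in $E$,
\[
\psi(z)\in\nn^{m-1}\setminus\nn^m.
\]

The image of $z$ in $\hat M$ is killed by $(x-\xi)^m$. So it lies in the generalized $\xi$-eigenspace of $x$, which $\psi$ identifies with $E/JE=E/\nn$. Since $m\geq2$, this image is zero. By (T1), $z$ is torsion in $M$. Thus $t^rz\in J\cH(\Gamma)$ for $r=\ord M$, while $\psi(t^rz)=\psi(z)\notin\nn^m$. By \eqref{eq-low},
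\[
2r\geq\beta-\deg z=2(n-1)(N-m)-2(N-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Parts (2) and (3) of Theorem \ref{thm-main}]
The upper bounds are Lemma \ref{lemma-easy}. If the lower bound in Part (2) is positive, take $n=\lfloor c/(3m(m-1))\rfloor$, which is then at least $2$, and apply Theorem \ref{thm-multiple}.
\end{proof}

\begin{remark}
For $m=2$, the knot $K'_n$ is, up to mirror image, the pretzel knot with $2n$ parameters $(2,3,\dots,3)$. So if $N\geq3$ and some root has multiplicity exactly two, the torsion width is unbounded even on alternating knots.
\end{remark}

\section{The Square Root Upper Bound}\label{sec-upper}

In this section all roots are simple. Put $\kappa=\frac32(N-1)$.

\subsection{Cutting a diagram}
The next lemma uses the usual averaging over dual bases of a Frobenius algebra. What matters is that its cost is linear in the number of boundary points.

\begin{lemma}\label{lemma-cut}
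Suppose a circle cuts a closed diagram $D$ into $T$ and $T'$, meeting it transversely in $b$ points on edges labeled $1$. Then
\[
\ord D\leq\kappa b+\max_Z\max\{\ord(\bar Z\cup T),\ \ord(Z\cup T')\},
\]
where $Z$ runs over the resolutions of $T$.
\end{lemma}

\begin{proof}
Put $C'=\bigoplus_Z\Hom(Z,C(T))\otimes_{\C[t]} C(Z\cup T')$. By (F2) and (T3), $\ord C'$ is at most the maximum in the statement. By (T2), it suffices to factor $t^{\kappa b}\id_{C(D)}$ through $C'$.

Let $\mu:C'\to C(D)$ be the evaluation $u\otimes v\mapsto u(v)$. For resolutions $Z,W$ of $T$, choose a homogeneous basis $\{u_i\}$ of $\Hom(Z,W)$. Let $\{u_i^*\}$ be the dual basis of $\Hom(W,Z)$. For $v\in C(W\cup T')$, define
\[
\mu^*(v)=\sum_Z\sum_iu_i\otimes u_i^*(v).
\]
The tensor $\sum_iu_i\otimes u_i^*$ is independent of the basis and natural in $W$. So $\mu^*:C(D)\to C'$ is a chain map. The composite $\mu\mu^*$ acts on $C(W\cup T')$ through the endomorphism $\zeta_W=\sum_Z\sum_iu_iu_i^*$ of $W$, which has degree $(N-1)b$.

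Set $t=1$ and fix a coloring $\omega$ of the $b$ boundary points that extends to some resolution of $T$. Write $W_\omega$ for the corresponding summand of $W$. It is a sum of colored webs. By (F2) and (F5), the morphism space between two colored webs with boundary $\omega$ is one-dimensional. Since the trace pairing is non-degenerate, all non-zero morphisms between them are isomorphisms. So we may regard the $W_\omega$ as vector spaces, and the trace as the matrix trace times a scalar $\epsilon_\omega\neq0$. Computing with matrix units, we see that $\zeta_W$ acts on $W_\omega$ as
\[
\epsilon_\omega^{-1}\sum_Z\dim Z_\omega.
\]
This number is non-zero and does not depend on $W$.

By interpolation, there is a polynomial in the boundary variables whose value at each such $\omega$ is the inverse of this number, and in which each variable has exponent at most $N-1$. Homogenize it with $t$ to a polynomial $f$ of degree $2(N-1)b$. Then $f\zeta_W-t^{\kappa b}\id_W$ is a homogeneous element of the free module $\End(W)$ and vanishes at $t=1$. So it is zero, and $f\mu\mu^*=t^{\kappa b}\id$.
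\end{proof}

\begin{lemma}\label{lemma-one}
A closed diagram with one crossing has $\ord\leq2N-1\leq2\kappa$.
\end{lemma}

\begin{proof}
In a coloring of $\Gamma_1$, the incoming edges have different colors. Interpolating as above, we find a homogeneous $f\in\C[x_1,x_2,t]$ with $f\cdot(x_1-x_2)=t^{2N-1}$ on $\Gamma_1$. The differential $d$ is one of $\chi_0,\chi_1$. Let $h$ be $f$ times the other, so that $dhd=\pm t^{2N-1}d$. If $t^sz=dy$, then $t^sdhz=\pm t^{2N-1+s}z$. The chain modules are free, so $t^{2N-1}z=\pm dhz$.
\end{proof}

\subsection{Planar separators}
We use the following theorem of Lipton and Tarjan \cite{LT}. Let a planar graph have $\nu$ vertices with non-negative weights. Then one can remove at most $\sqrt{8\nu}$ vertices and divide the rest into two sets, with no edge between them, each of which has at most $\frac23$ of the total weight.

\begin{proof}[Proof of the upper bound in Part (1) of Theorem \ref{thm-main}]
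Let $D\subset S^2$ be a diagram of $L$ with at most $c$ crossings. By (T3), we may assume that $D$ is connected and has a crossing. For a set $A$ of crossings, let $b(A)$ be the number of edges of $D$ with exactly one end in $A$. Let $U_A$ be a regular neighborhood of $A$ and the edges with both ends in $A$. Its boundary meets $D$ in $b(A)$ points.

A \emph{filling} of a component $U$ of $U_A$ is a closed diagram that agrees with $D$ in $U$ and has no crossings outside $U$. Let $\tau(A)$ be the supremum of $\ord$ over all fillings of all components of $U_A$. For a partition $A=\bigsqcup_jA_j$, we have
\begin{equation}\label{eq-recursion}
\tau(A)\leq\max_j\tau(A_j)+\kappa\sum_jb(A_j).
\end{equation}
To see this, choose the $U_{A_j}$ disjoint and in the interior of $U_A$. Given a filling of $U$, apply Lemma \ref{lemma-cut} successively along the boundary circles of the $U_{A_j}$ that lie in $U$. Each application keeps one side of a circle and replaces the other by a web. We continue with the circles on the side that is kept, so each circle is used at most once along any branch. Every final diagram is either a web, with $\ord=0$, or a filling of a component of some $U_{A_j}$. This proves \eqref{eq-recursion}.

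We now show by induction on $|A|\geq1$ that
\begin{equation}\label{eq-tau}
\tau(A)\leq\kappa\big(3b(A)+660\sqrt{|A|}\big).
\end{equation}
For $|A|=1$, Lemma \ref{lemma-one} gives $\tau(A)\leq2\kappa$. For $|A|>1$, apply the separator theorem twice to the graph induced on $A$. The first time, give each vertex weight $1$. The second time, weight it by the number of its edges that leave $A$. Let $V$ be the union of the two removed sets, so that $|V|\leq6\sqrt{|A|}$.

The two divisions cut $A\setminus V$ into at most four sets $A_j$, with no edges between them. They satisfy
\[
|A_j|\leq\tfrac23|A|,\qquad b(A_j)\leq\tfrac23b(A)+4|V|.
\]
Together with the singletons of $V$, they form a partition of $A$ for which the sum in \eqref{eq-recursion} is at most $b(A)+8|V|$. Use the induction hypothesis for the sets $A_j$ and Lemma \ref{lemma-one} for the singletons. This gives
\begin{align*}
\tau(A)/\kappa&\leq\Big(2b(A)+12|V|+660\sqrt{2|A|/3}\Big)+b(A)+8|V|\\
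&\leq3b(A)+(120+539)\sqrt{|A|},
\end{align*}
which proves \eqref{eq-tau}.

Finally, let $A$ be the set of all crossings. Then $b(A)=0$ and $D$ is a filling of $U_A$. So $k\cdot\tw_P(L)\leq660\kappa\sqrt c=990(N-1)\sqrt c$.
\end{proof}

\end{document}
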